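\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Exa}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Finite speed for long-range first-passage percolation -- one big jump on every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
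\maketitle

\begin{abstract}
We determine when the simple epidemic on $\Z^d$, or long-range first-passage percolation, spreads at finite speed.
Let a site infect the site at displacement $z$ at rate $J(z)$, where $J$ has the symmetries of the lattice, and let $a_k = 2^{k(d+1)}\sum_{2^{k-1}<|z|\le 2^k}J(z)$.
The speed is finite if and only if $\sum_k a_k^{2/(d+1)}<\infty$.
For $d=1$ this is Mollison's finite variance condition, while for $d\ge2$ it is not equivalent to any moment condition.
We also treat the critical kernel $J(z)\sim\lambda|z|^{-2d-1}$, which lies between the linear and polynomial regimes of Chatterjee and Dey.
There the infected set at time $t$ is asymptotically a Euclidean ball, with radius of order $t(\log t)^{(d+1)/2}$.
The proofs apply a principle of one big jump to each dyadic scale in turn.

\smallskip
\noindent{\bf MSC:} 60K35 $\cdot$ 60J80 $\cdot$ 82B43
\end{abstract}

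\section{Introduction}
This article gives a necessary and sufficient condition for a spatial epidemic with long-range contacts to spread at finite speed.
In dimension one the answer goes back to Mollison \cite{Mol72}, who identified the condition as
\begin{equation}\label{eq:mollison}
  \sum_{z\in\Z} z^2J(z)<\infty,
\end{equation}
where $J(z)$ is the rate at which an infected site infects the site at displacement $z$.
In general dimension, Chatterjee and Dey \cite{CD16} studied kernels $J(z)=|z|^{-\alpha+o(1)}$.
They proved that the infected set grows linearly if $\alpha>2d+1$, and that its diameter at time $t$ is $t^{1/(\alpha-2d)+o(1)}$ if $2d<\alpha<2d+1$; see \cite{HF14} for the same transition in the physics literature.
These results do not decide what happens at $\alpha=2d+1$.
To our knowledge, no counterpart of \eqref{eq:mollison} has been found for any $d\ge2$.

The model is as follows.
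Every pair of sites $x,y\in\Z^d$ is joined by an edge with an independent exponential weight of rate $J(x-y)$.
The passage time $T(x,y)$ is the least total weight of a path from $x$ to $y$, and $B_t=\{x:T(0,x)\le t\}$ is the set infected at time $t$.
The natural guess for the analogue of \eqref{eq:mollison} is that $J$ should have a finite moment of order $d+1$.
That moment is comparable to $\sum_k a_k$, where
\[
  a_k\coloneqq 2^{k(d+1)}\sum_{2^{k-1}<|z|\le2^k}J(z).
\]
The guess is wrong for $d\ge2$. We show that
\[
  B_t\text{ grows linearly}\quad\Longleftrightarrow\quad\sum_{k\ge0}a_k^{2/(d+1)}<\infty
\]
(Theorem \ref{thm:criterion}).
When the series diverges and its terms are bounded, its partial sums give the order of the passage times (Theorem \ref{thm:order}).
For $J(z)\sim\lambda|z|^{-2d-1}$ we prove that $B_t$ is asymptotically a Euclidean ball, with radius of order $t(\log t)^{(d+1)/2}$ (Theorem \ref{thm:ball}).

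The heuristic is an analogue of the principle of one big jump that Stonner \cite{Sto26} proved for branching random walks.
There, the mass found far ahead of the mean is, to first order, the mass of the population times the elapsed time times the probability of a big jump.
The proof cuts ancestral lines in two, controls the exceptional pieces by the many-to-one formula, and replaces the remaining independent pieces by their means.
Our proofs loosely resemble this scheme, though they use none of the theorems of \cite{Sto26}.
The epidemic is a branching random walk in which births onto occupied sites are discarded.
Its speed is not decided by any single jump, but big jumps can be treated one scale at a time.

Suppose that the edges shorter than $\ell=2^k$ produce the speed $v$.
During the time $\ell/v$ a ball of radius $\ell$ emits about $a_k/v$ jumps of length $\ell$, and each of them saves a distance of order $\ell$.
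On a stretch of length $s$, a path can afford to move sideways by $\sqrt{s\ell}$ to reach such a jump.
The region it can search has volume $\ell^d(s/\ell)^{(d+1)/2}$.
It therefore finds one big jump on every stretch of length $s=\ell(v/a_k)^{2/(d+1)}$.
The speed is multiplied by about $1+\ell/s$, which means that $v^{2/(d+1)}$ increases by about $a_k^{2/(d+1)}$.

\subsection{Notation and overview}
We write $|x|$ for the Euclidean norm, $e_1$ for the first unit vector and $\#A$ for the cardinality of $A$.
The length of the edge $\{x,y\}$ is $|x-y|$.
The relation $f\asymp g$ means that $f/g$ is eventually bounded away from $0$ and $\infty$, and $f\sim g$ means $f/g\to1$.
Unnumbered constants $c,C$ may change from line to line.
Throughout,
\[
  p\coloneqq\frac2{d+1}\in(0,1].
\]

Section \ref{sec:results} contains the model, examples and results.
The proofs are in Sections \ref{sec:proof} and \ref{sec:lower}, and are outlined in Section \ref{sec:overview}.

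\section{Model setup and main results}\label{sec:results}
\subsection{Long-range first-passage percolation}
Let $d\ge1$ and let $J:\Z^d\to[0,\infty)$ satisfy $J(0)=0$ and $J(z)=J(-z)$.
Let $\omega_{\{x,y\}}$, $x\ne y$, be independent exponential random variables with rates $J(x-y)$; a weight of rate $0$ is infinite.
For a finite path $\pi$, let $\omega(\pi)$ be the sum of the weights of its edges and let $N(\pi)$ be their number.
Put
\[
  T(x,y)\coloneqq\inf_{\pi:x\to y}\omega(\pi),\qquad B_t\coloneqq\{x\in\Z^d:T(0,x)\le t\}.
\]
The inner and outer radii of $B_t$ are
\[
  R_t^-\coloneqq\min\{|x|:x\notin B_t\},\qquad R_t^+\coloneqq\max\{|x|:x\in B_t\}.
\]
For $k\ge0$, let $T_k(x,y)$ be the passage time when only edges of length at most $2^k$ may be used, and set $T_\infty\coloneqq T$.
We say that an edge $\{x,x+z\}$ has \emph{scale} $k$ if $z$ belongs to
\[
  \cS_k\coloneqq\{z\in\Z^d:2^{k-1}<|z|\le2^k\}.
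\]
Thus $T_k$ is independent of the weights of the edges of scale greater than $k$.

\subsection{Assumptions, examples and result statement}
We always assume that
\begin{equation}\tag{A1}\label{A1}
\begin{gathered}
  J\text{ is invariant under permutations and sign changes of the coordinates,}\\
  J(e_1)>0,\qquad \|J\|\coloneqq\sum_zJ(z)<\infty .
\end{gathered}
\end{equation}
Then $\bbE[T_0(0,x)]\le\sqrt d\,|x|/J(e_1)$.
By Kingman's subadditive ergodic theorem \cite{Kin73}, for every $x\in\Z^d$ the ratio $T(0,nx)/n$ converges almost surely and in $L^1$ to a constant $\mu(x)$.
The \emph{time constant} $\mu$ extends to a seminorm on $\R^d$.

Define
\[
  a_k\coloneqq2^{k(d+1)}\sum_{z\in\cS_k}J(z),\qquad
  V_k\coloneqq\Big(\sum_{j=0}^k(a_j\wedge1)^p\Big)^{1/p}.
\]
For $2^k\le r<2^{k+1}$ let $V(r)\coloneqq V_k$ and $\tau(r)\coloneqq r/V(r)$.
Whether or not $V_k$ is bounded, we have $V_{k+1}/V_k\to1$. Hence
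\begin{equation}\label{eq:slow}
  V(\delta r)\sim V(r)\quad\text{for every }\delta>0,\qquad\text{and}\qquad\tau(2^{k+1})/\tau(2^k)\to2 .
\end{equation}
The finer results need one of the conditions
\begin{gather}
  a^*\coloneqq\sup_ka_k<\infty,\tag{A2}\label{A2}\\
  J(z)\sim\lambda|z|^{-2d-1}\ \text{ as }|z|\to\infty,\ \text{ for some }\lambda>0.\tag{A3}\label{A3}
\end{gather}
Under \eqref{A3} the sequence $a_k$ has a positive finite limit. So \eqref{A2} holds and $V(r)\asymp(\log r)^{(d+1)/2}$.

\begin{Exa}\label{exa}
(a) Let $J(z)=|z|^{-\alpha}$ with $\alpha>d$.
Then $a_k\asymp2^{k(2d+1-\alpha)}$, so $\sum_ka_k^p$ is finite exactly when $\alpha>2d+1$.
As $\alpha\downarrow2d+1$ we have $\sup_kV_k\asymp(\alpha-2d-1)^{-(d+1)/2}$.

\smallskip\noindent
(b) Let $J(z)=|z|^{-2d-1}(\log(\e+|z|))^{-b}$ with $b\ge0$.
Then $a_k\asymp k^{-b}$, and
\[
  V(r)\asymp\begin{cases}(\log r)^{(d+1)/2-b},&b<(d+1)/2,\\(\log\log r)^{(d+1)/2},&b=(d+1)/2,\\1,&b>(d+1)/2.\end{cases}
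\]
The moment of order $d+1$ is finite as soon as $b>1$.

\smallskip\noindent
(c) Every bounded non-negative sequence with $a_0>0$ arises from a kernel satisfying \eqref{A1}.
It suffices to give each of the points $\pm2^ke_i$, $1\le i\le d$, the rate $a_k2^{-k(d+1)}/(2d)$.
\end{Exa}

We can now state the results.

\begin{Thm}\label{thm:criterion}
Assume \eqref{A1}.
\begin{enumerate}[(I)]
\item If $\sum_ka_k^{2/(d+1)}<\infty$, then $\mu$ is a norm, and $t^{-1}B_t$ converges almost surely to $\{x\in\R^d:\mu(x)\le1\}$ in the Hausdorff distance.
\item If $\sum_ka_k^{2/(d+1)}=\infty$, then $\mu\equiv0$, and $R_t^-/t\to\infty$ almost surely.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{thm:order}
Assume \eqref{A1} and \eqref{A2}.
There are $c,C\in(0,\infty)$, depending only on $d$, $J(e_1)$ and $a^*$, such that for all sufficiently large $|x|$,
\begin{equation}\label{eq:order}
  c\,\frac{|x|}{V(|x|)}\le\bbE[T(0,x)]\le C\,\frac{|x|}{V(|x|)}.
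\end{equation}
Moreover, $T(0,x)/\bbE[T(0,x)]\to1$ in $L^1$ as $|x|\to\infty$.
\end{Thm}

\begin{Thm}\label{thm:ball}
Assume \eqref{A1} and \eqref{A3}.
There is a deterministic function $\rho(t)\asymp t(\log t)^{(d+1)/2}$ such that, as $t\to\infty$,
\[
  \frac{R_t^-}{\rho(t)}\to1\quad\text{and}\quad\frac{R_t^+}{\rho(t)}\to1\qquad\text{in probability.}
\]
\end{Thm}

\begin{Rem}\label{rem:main}
(a) For $d=1$ the condition in Theorem \ref{thm:criterion} is \eqref{eq:mollison}.
For $d\ge2$, Example \ref{exa} (b) with $1<b\le(d+1)/2$ has infinite speed and a finite moment of order $d+1$.
In fact, for $d\ge2$ there is no function $\psi\ge0$ such that finite speed is equivalent to $\sum_z\psi(|z|)J(z)<\infty$; see Appendix \ref{app:example}.

\smallskip\noindent
(b) The constants in \eqref{eq:order} are uniform in Example \ref{exa} (a) for $\alpha\ge2d+1$.
Hence the speed $1/\mu(e_1)$ diverges at the order $(\alpha-2d-1)^{-(d+1)/2}$ as $\alpha\downarrow2d+1$.

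\smallskip\noindent
(c) Similar thresholds have been studied in related models.
For a continuum growth model with random outbursts, Gou\'er\'e and Marchand \cite{GM08} gave a necessary and a sufficient condition for linear growth.
In dyadic form these correspond to $\sum_k a_k<\infty$ and $\sum_k a_k^{1/d}<\infty$, so our exponent lies between theirs.
Their work builds on estimates for greedy lattice animals \cite{CGGK93,Mar02}, which leave a gap of the same kind.
For directed last-passage percolation with heavy-tailed weights, Ganguly, Ginsburg and Nam \cite{GGN24} showed that the natural moment condition does not imply linear growth.
They collect weight on many scales at the price of small detours, and Section \ref{sec:part1} uses the same geometric idea.

\smallskip\noindent
(d) Theorem \ref{thm:ball} identifies the limit shape but only the order of its radius.
We do not prove that $\rho(t)/(t(\log t)^{(d+1)/2})$ converges, and we make no almost sure statement at the critical exponent.
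\end{Rem}

\section{Proof of Theorems \ref{thm:criterion}, \ref{thm: order}}\label{sec:proof}
\makeatletter\def\@currentlabel{\ref*{thm:order} and \ref*{thm:ball}}\label{thm: order}\makeatother

\subsection{Preliminaries}
\subsubsection*{Counting paths}
If $\omega$ is exponential with rate $\theta$ and $\beta>0$, then
\begin{equation}\label{eq:laplace}
  \bbE[\e^{-\beta\omega}]=\frac{\theta}{\theta+\beta}\le\frac\theta\beta .
\end{equation}
Summing this bound over paths takes the place of the many-to-one formula.

\begin{Lemma}\label{lem:hops}
Almost surely, for every $t$ only finitely many self-avoiding paths from $0$ have weight at most $t$.
In particular, $B_t$ is finite and geodesics exist.
The number $N_x$ of edges of the geodesic from $0$ to $x\ne0$ satisfies
\[
  \bbE[N_x+1]\le C\,\bbE[T(0,x)],
\]
where $C$ depends only on $\|J\|$.
\end{Lemma}
\begin{proof}
Let $\beta=2\e\|J\|$. Summing over self-avoiding paths from $0$ and using \eqref{eq:laplace}, we get
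\[
  \bbE\Big[\sum_\pi\e^{N(\pi)-\beta\omega(\pi)}\Big]\le\sum_{n\ge0}\Big(\frac{\e\|J\|}\beta\Big)^n=2 .
\]
This proves the first claim.
Since $s\le\e^s$, it also gives $\bbE[N_x]\le\beta\,\bbE[T(0,x)]+2$.
Finally, $T(0,x)$ is at least the smallest weight of an edge at $0$, so $\bbE[T(0,x)]\ge1/\|J\|$.
\end{proof}

\subsubsection*{The infected set as a Markov chain}
Fix $k\in\{0,1,\dots,\infty\}$.
By the lack of memory of the weights, $S_t\coloneqq\{y:T_k(0,y)\le t\}$ is a Markov chain on the finite subsets of $\Z^d$.
Started from a set $S$, the chain reaches $x$ at a time distributed as $T_k(S,x)\coloneqq\min_{y\in S}T_k(y,x)$.
The variance bound below is due to Aldous \cite{Ald16}; we include its short proof.

\begin{Lemma}\label{lem:markov}
\begin{enumerate}[(a)]
\item For $k\le\infty$ and all integers $j\ge0$,
\[
  \bbP\big(T_k(0,x)>2j\,\bbE[T_k(0,x)]\big)\le2^{-j}.
\]
Consequently $\bbE[T_k(0,x)^2]\le C\,\bbE[T_k(0,x)]^2$.
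Also, the maximum of $n$ passage times with means at most $m$ has mean at most $2m(\log_2n+3)$.
\item For $k<\infty$,
\[
  \Var[T_k(0,x)]\le\bbE[T_k(0,x)]\,\max_{|z|\le2^k}\bbE[T_k(0,z)].
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
Write $\zeta=T_k(0,x)$.

(a) Since $0\in S_s$, the Markov property gives $\bbP(\zeta>s+t)\le\bbP(\zeta>s)\bbP(\zeta>t)$.
Markov's inequality gives $\bbP(\zeta>2\bbE[\zeta])\le1/2$, and the tail bound follows.
The two consequences follow by summing it, after a union bound for the second.

(b) Put $\varphi(S)=\bbE[T_k(S,x)]$.
The process $\varphi(S_t)+t\wedge\zeta$ is the conditional expectation of $\zeta$ given $(S_s)_{s\le t}$.
It is a square-integrable martingale of finite variation, so $\Var[\zeta]$ is the expected sum of its squared jumps.
These jumps are non-positive, and their absolute values add up to $\varphi(\{0\})=\bbE[\zeta]$.
If the chain moves from $S$ to $S\cup\{y\}$, there is $y'\in S$ with $|y-y'|\le2^k$, and
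\[
  T_k(S,x)\le T_k(y',y)+T_k(S\cup\{y\},x).
\]
So every jump has absolute value at most $\max_{|z|\le2^k}\bbE[T_k(0,z)]$.
\end{proof}

\subsection{Overview}\label{sec:overview}
Both bounds on $T_k$ are proved by induction on $k$.
We cut a path at its edges of scale $k$ and use that the pieces in between depend only on smaller scales.

In Part 1 we choose one big jump per stretch and replace the remaining pieces by their means.
This gives the upper bound, Proposition \ref{prop:upper}.
For the lower bound, Proposition \ref{prop:lower}, we sum over all choices of big jumps and replace the remaining pieces by their Laplace transforms.

In Part 2 we use the lower bound to show that jumps comparable to the whole distance are unlikely.
Once they are removed, Lemma \ref{lem:markov} yields a law of large numbers, and Theorems \ref{thm:criterion} and \ref{thm:order} follow.
In Part 3 we compare the critical model with a rotated and enlarged copy of itself, which shows that the limit shape is round.

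\subsection{Part 1: The gain from one big jump}\label{sec:part1}
\begin{Prop}\label{prop:upper}
Assume \eqref{A1}.
There is $C_1$, depending only on $d$ and $J(e_1)$, such that
\[
  \bbE[T_k(0,x)]\le C_1\frac{|x|+2^k}{V_k}\qquad\text{for all }k\ge0,\ x\in\Z^d .
\]
\end{Prop}

The proof rests on the following induction step.
Given $\eta\in(0,1)$, we say that $\mathrm U(k,v)$ holds if
\[
  \bbE[T_k(0,x)]\le\frac{|x|+\eta2^{k+2}}v\qquad\text{for all }x\in\Z^d .
\]
This property is preserved when $k$ increases or $v$ decreases.

\begin{Lemma}\label{lem:step}
There is $\eta=\eta(d)\in(0,1)$ with the following property.
Suppose that $k\ge2$, $\eta2^k\ge2\sqrt d$ and $0<a\le a_k\wedge\eta v$.
Then $\mathrm U(k-2,v)$ implies $\mathrm U(k,v')$, where $(v')^p=v^p+p\eta a^p/4$.
\end{Lemma}
\begin{proof}
Put
\[
  \ell=2^k,\qquad\gamma=\frac1{2\sqrt d},\qquad s=\ell\Big(\frac va\Big)^p,\qquad b=\sqrt{\frac{\gamma s\ell}{20}}.
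\]
We require $\eta^{-p}\ge20/\gamma$. Then $s\ge20\ell/\gamma\ge40\ell$ and $b\ge\ell\ge2\sqrt d$.

\medskip\noindent
\textbf{Step 1:} \emph{One stretch.}
We claim that, for $\eta$ small enough,
\begin{equation}\label{eq:stretch}
  v\,\bbE[T_k(0,x)]\le|x|-\eta\ell\qquad\text{whenever }s\le|x|\le3s .
\end{equation}
Let $u=x/|x|$, and write $w^\perp=w-(w\cdot u)u$ for $w\in\R^d$. Define
\[
  \Gamma=\{y\in\Z^d:s/4\le y\cdot u\le s/2,\ |y^\perp|\le b\},\qquad
  Z=\{z\in\cS_k:z\cdot u\ge\gamma\ell\}.
\]
Call a pair $(y,z)\in\Gamma\times Z$ \emph{good} if $\omega_{\{y,y+z\}}\le\gamma\ell/(4v)$.
Different pairs correspond to different edges, because $z\cdot u>0$.

We first bound the probability that a good pair exists.
Since $b\ge2\sqrt d$ and $s\ge80\sqrt d$, a volume comparison gives $\#\Gamma\ge c\,s\,b^{d-1}$ with $c=c(d)>0$.
The average of $(z'\cdot u)^2$ over the images $z'$ of $z$ under the $2^dd!$ lattice symmetries is $|z|^2/d$.
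Hence every $z\in\cS_k$ has an image in $Z$, and \eqref{A1} gives
\[
  \sum_{z\in Z}J(z)\ge\frac{a\,\ell^{-d-1}}{2^dd!}.
\]
It follows that
\[
  \#\Gamma\cdot\sum_{z\in Z}J(z)\cdot\frac{\gamma\ell}{4v}\ge c'\Big(\frac s\ell\Big)^{(d+1)/2}\frac av=c',
\]
where $c'>0$ depends only on $d$.
So a good pair exists with probability at least $q\coloneqq1-\e^{-c'}$.

Next we bound the detour.
If $w\cdot u\ge s/4$, then $|w|\le w\cdot u+2|w^\perp|^2/s$.
For $(y,z)\in\Gamma\times Z$ this applies to $w=y$, where $|w^\perp|\le b$, and to $w=x-y-z$, where $|w^\perp|\le2b$. Therefore
\[
  |y|+|x-y-z|\le|x|-z\cdot u+\frac{10b^2}s\le|x|-\frac{\gamma\ell}2 .
\]

Now condition on the weights of scale $k$.
If there is a good pair, take the first one in some fixed order and use
\[
  T_k(0,x)\le T_{k-2}(0,y)+\omega_{\{y,y+z\}}+T_{k-2}(y+z,x).
\]
By independence and $\mathrm U(k-2,v)$, the conditional mean of $vT_k(0,x)$ is then at most $|x|+2\eta\ell-\gamma\ell/4$.
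If there is no good pair, it is at most $|x|+\eta\ell$. Thus
\[
  v\,\bbE[T_k(0,x)]\le|x|+2\eta\ell-q\gamma\ell/4 .
\]
This gives \eqref{eq:stretch} if we also require $\eta\le q\gamma/12$.

\medskip\noindent
\textbf{Step 2:} \emph{Arbitrary distances.}
Let $x\ne0$ and $n=\lfloor|x|/(2s)\rfloor$.
For $0\le i\le n$ let $x_i$ be a lattice point closest to $2si\,x/|x|$.
Then $|x_{i+1}-x_i|$ differs from $2s$ by at most $\sqrt d\le\eta\ell/2$.
Apply \eqref{eq:stretch} to these $n$ stretches, and $\mathrm U(k-2,v)$ to the remaining one from $x_n$ to $x$. We obtain
\begin{align*}
  v\,\bbE[T_k(0,x)]&\le n\big(2s+\sqrt d-\eta\ell\big)+\big(|x|-2sn+\sqrt d+\eta\ell\big)\\
  &\le|x|-\frac{n\eta\ell}2+\frac{3\eta\ell}2\le(1-\eps)|x|+2\eta\ell,
\end{align*}
where $\eps=\eta\ell/(4s)=\frac\eta4(a/v)^p\le\frac14$.
Since $2\eta\ell/(1-\eps)\le\eta2^{k+2}$, this proves $\mathrm U(k,v/(1-\eps))$.
The lemma follows from $(1-\eps)^{-p}\ge1+p\eps$.
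\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $v_*=J(e_1)/\sqrt d$.
Nearest-neighbour paths show that $\mathrm U(k,v_*)$ holds for all $k$.
Let $k_0$ be the least $k\ge2$ with $\eta2^k\ge2\sqrt d$.

Apply Lemma \ref{lem:step} with $a=a_j\wedge\eta v_*$ successively to all $j\in[k_0,k]$ of one parity, skipping those with $a_j=0$.
For the better of the two parities, this gives $\mathrm U(k,v)$ with
\[
  v^p=v_*^p+\frac{p\eta}8\sum_{k_0\le j\le k}(a_j\wedge\eta v_*)^p .
\]
The scales $j<k_0$ contribute at most $k_0$ to $V_k^p$.
Hence $v\ge cV_k$, with $c>0$ depending only on $d$ and $J(e_1)$.
\end{proof}

\subsection{Part 2: A weak law of large numbers}
In this part we assume \eqref{A1} and \eqref{A2}, except in the proof of Theorem \ref{thm:criterion}.
The main input is the following lower bound, which is proved in Section \ref{sec:lower}.

\begin{Prop}\label{prop:lower}
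There is $C_2$, depending only on $d$, $J(e_1)$ and $a^*$, such that for all $k\ge0$, $x\in\Z^d$ and $t\ge0$,
\[
  \bbP(T_k(0,x)\le t)\le16\exp\Big(\frac{C_2t}{\tau(2^k)}-\frac{|x|}{2^{k+1}}\Big).
\]
\end{Prop}

Let $\cE_k(t)$ be the event that some path from $0$ of weight at most $t$ contains an edge longer than $2^k$.
Outside $\cE_k(t)$, we have $T(0,x)=T_k(0,x)$ for every $x\in B_t$.

\begin{Lemma}\label{lem:bigjump}
For every $L>0$, we have $\bbP\big(\cE_k(L\tau(2^k))\big)\to0$ as $k\to\infty$.
\end{Lemma}
\begin{proof}
Let $t=L\tau(2^k)$.
On $\cE_k(t)$, the first long edge $\{y,y+z\}$ of the path satisfies $T_k(0,y)\le t$ and $\omega_{\{y,y+z\}}\le t$.
For fixed $y$ and $z$ these two events are independent. Hence
\[
  \bbP(\cE_k(t))\le\sum_y\bbP(T_k(0,y)\le t)\cdot t\cdot\sum_{|z|>2^k}J(z).
\]
By Proposition \ref{prop:lower}, the first factor is at most $C\e^{C_2L}2^{kd}$.
The last factor is at most $2^{-k(d+1)}\sup_{j>k}a_j$. Therefore
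\[
  \bbP(\cE_k(t))\le CL\e^{C_2L}\,\frac{\sup_{j>k}a_j}{V_k}.
\]
If $V_k\to\infty$, this tends to zero by \eqref{A2}.
If $V_k$ is bounded, it tends to zero because then $a_j\to0$.
\end{proof}

\begin{Lemma}\label{lem:lln}
For every $K\ge1$, as $r\to\infty$,
\[
  \frac1{\tau(r)}\,\bbE\Big[\max_{|x|,|y|\le Kr}\big|T(x,y)-\bbE[T(x,y)]\big|\Big]\to0 .
\]
\end{Lemma}
\begin{proof}
Fix $\delta\in(0,1)$ and define $k=k(r)$ by $2^k\le\delta r<2^{k+1}$.
By \eqref{eq:slow}, for large $r$ we have $\delta\tau(r)/2\le\tau(2^k)\le2\delta\tau(r)$ and $V_k\ge V(r)/2$.
The constants $C$ below do not depend on $\delta$ or $K$.

\medskip\noindent
\textbf{Step 1:} \emph{One pair of points.}
Let $|x|\le Kr$, and abbreviate $T=T(0,x)$ and $T_k=T_k(0,x)$.
Proposition \ref{prop:upper} and Lemma \ref{lem:markov} give, for large $r$,
\[
  \bbE[T_k]\le CK\tau(r),\qquad\bbE[T_k^2]\le CK^2\tau(r)^2,\qquad\Var[T_k]\le CK\delta\,\tau(r)^2 .
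\]
For every $L>0$,
\[
  \bbP(T\ne T_k)\le\bbP(T_k>L\tau(r))+\bbP\big(\cE_k(L\tau(r))\big)\le\frac{CK}L+o(1)
\]
by Lemma \ref{lem:bigjump}.
So $\bbP(T\ne T_k)\to0$ uniformly in $x$.
The Cauchy--Schwarz inequality then gives $\bbE[T_k-T]=o(\tau(r))$. Hence
\[
  \bbE\big|T-\bbE[T]\big|\le\Var[T_k]^{1/2}+2\,\bbE[T_k-T]\le\big(C\sqrt{K\delta}+o(1)\big)\tau(r).
\]
As $\delta$ is arbitrary, for every $K$ we have
\begin{equation}\label{eq:pointwise}
  \max_{|x|\le Kr}\bbE\big|T(0,x)-\bbE[T(0,x)]\big|=o(\tau(r)).
\end{equation}

\medskip\noindent
\textbf{Step 2:} \emph{Chaining.}
Let $[x]_j=2^j\lfloor2^{-j}x\rfloor$, with the integer part taken in each coordinate.
Then $[x]_{j+1}$ is determined by $[x]_j$ and lies within distance $\sqrt d\,2^j$ of it.
By Proposition \ref{prop:upper}, the passage time between these two points has mean at most $C\tau(2^j)$.

For $j\le k$, the point $[x]_j$ takes at most $(4Kr/2^j)^d$ values as $x$ ranges over $|x|\le Kr$.
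Put $\Xi=\max_{|x|\le Kr}T(x,[x]_k)$.
By Lemma \ref{lem:markov} (a) and the geometric growth of $\tau(2^j)$ in \eqref{eq:slow},
\[
  \bbE[\Xi]\le C\sum_{j<k}\tau(2^j)\log\frac{4Kr}{2^j}\le C\tau(2^k)\log\frac{8K}\delta\le C\delta\log\frac{8K}\delta\;\tau(r).
\]
For $|x|,|y|\le Kr$ we have $|T(x,y)-T([x]_k,[y]_k)|\le2\Xi$.
The number of pairs $([x]_k,[y]_k)$ is bounded in $r$, and \eqref{eq:pointwise}, with a larger $K$, applies to each of them.
So the upper limit of the quantity in the lemma is at most $C\delta\log(8K/\delta)$.
Now let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
The upper bound in \eqref{eq:order} is Proposition \ref{prop:upper} with $2^k\le|x|<2^{k+1}$.

For the lower bound, let $2^{k+4}\le|x|<2^{k+5}$ and $t=\tau(2^k)/C_2$.
By Proposition \ref{prop:lower} and Lemma \ref{lem:bigjump}, for large $|x|$,
\[
  \bbP(T(0,x)\le t)\le16\e^{-7}+\bbP(\cE_k(t))\le\frac12 .
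\]
Hence $\bbE[T(0,x)]\ge t/2\ge\tau(|x|)/(64C_2)$.
The convergence in $L^1$ follows from this bound and \eqref{eq:pointwise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If $\sum_ka_k^p<\infty$, then \eqref{A2} holds and $V$ is bounded.
So \eqref{eq:order} shows that $\mu$ is a norm.

If $\sum_ka_k^p=\infty$, then $V_k\to\infty$.
Proposition \ref{prop:upper}, which does not require \eqref{A2}, gives $\mu(x)\le C_1|x|/V_k$ for every $k$. So $\mu\equiv0$.

In both cases the statements about $B_t$ follow from the almost sure relation $T(0,x)=\mu(x)+o(|x|)$, see Appendix \ref{app:shape}.
\end{proof}

\subsection{Part 3: Conclusion}
We now assume \eqref{A1} and \eqref{A3} and prove Theorem \ref{thm:ball}.
For $x\ne0$ and $r\ge1$ put
\[
  g(x)\coloneqq\frac{\bbE[T(0,x)]}{|x|},\qquad
  g_-(r)\coloneqq\min_{r\le|x|\le2r}g(x),\qquad
  g_+(r)\coloneqq\max_{r\le|x|\le2r}g(x).
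\]
The first lemma compares different directions.
It uses that the long edges are approximately invariant under rotations, and under scaling of space and time by the same factor.

\begin{Lemma}\label{lem:rotate}
For every $\delta>0$ there is $M_0$ such that $g(y)\le(1+2\delta)g(x)$ whenever $x\ne0$ and $|y|\ge M_0|x|$.
\end{Lemma}
\begin{proof}
Let $M=|y|/|x|$, and let $\Phi$ be $M$ times an orthogonal map such that $\Phi x=y$.
The cells
\[
  D_u\coloneqq\Z^d\cap\Phi\big(u+[-\tfrac12,\tfrac12)^d\big),\qquad u\in\Z^d,
\]
partition $\Z^d$, and $0\in D_0$, $y\in D_x$.
As $M\to\infty$, we have $\#D_u\sim M^d$ uniformly in $u$ and in the orthogonal map.
If $w\in D_u$ and $w'\in D_{u'}$, then $|w-w'|$ differs from $M|u-u'|$ by at most $M\sqrt d$.
By \eqref{A3}, there is therefore $R=R(\delta)\ge\sqrt d+1$ such that, for all large $M$,
\begin{equation}\label{eq:cells}
  \Lambda(u,u')\coloneqq\sum_{w\in D_u,\,w'\in D_{u'}}J(w-w')\ge\frac{J(u-u')}{(1+\delta)M}>0
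  \qquad\text{if }|u-u'|>R .
\end{equation}

We define a second family of weights. For $|u-u'|>R$ let
\[
  \tilde\omega_{\{u,u'\}}\coloneqq\frac{\Lambda(u,u')}{J(u-u')}\min_{w\in D_u,\,w'\in D_{u'}}\omega_{\{w,w'\}}.
\]
For $|u-u'|\le R$ let $\tilde\omega_{\{u,u'\}}$ be new independent exponential variables of rate $J(u-u')$.
Then $\tilde\omega$ has the same law as $\omega$.
The edges $\{w,w'\}$ in the above minima are all longer than $M$.

Let $\pi$ be the $\tilde\omega$-geodesic from $0$ to $x$, and let $N=N(\pi)$.
Replace each edge $\{u,u'\}$ of $\pi$ that is longer than $R$ by the edge $\{w,w'\}$ that attains the minimum.
By \eqref{eq:cells}, these edges have total $\omega$-weight at most $(1+\delta)M\tilde\omega(\pi)$.

To obtain a path from $0$ to $y$ we must close at most $N+1$ gaps.
A gap that corresponds to $j\ge0$ consecutive short edges of $\pi$ has length at most $M(jR+\sqrt d)$.
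We close each gap by a $T_k$-geodesic, where $2^k\le M<2^{k+1}$.
The endpoints of the gaps are independent of $T_k$.
So by Proposition \ref{prop:upper}, the conditional mean of the total cost of the gaps is at most $2C_1RM(N+1)/V(M)$.
Together with Lemma \ref{lem:hops}, this gives
\[
  \bbE[T(0,y)]\le\Big(1+\delta+\frac{CR}{V(M)}\Big)M\,\bbE[T(0,x)].
\]
Since $V(M)\to\infty$, the lemma follows.
\end{proof}

The second lemma says that little is gained by passing to a fixed multiple of the distance.

\begin{Lemma}\label{lem:chop}
For every $M\ge2$, we have $\liminf_{r\to\infty}g_-(Mr)/g_-(r)\ge1-1/M$.
\end{Lemma}
\begin{proof}
Fix $\delta\in(0,1)$ and let $Mr\le|y|\le2Mr$.
By \eqref{eq:order} and Lemmas \ref{lem:bigjump} and \ref{lem:lln}, the following two statements hold with probability tending to one as $r\to\infty$, uniformly in $y$.
\begin{enumerate}[(i)]
\item The geodesic from $0$ to $y$ has no edge longer than $r$.
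\item $T(x,x')\ge(1-\delta)g_-(r)|x-x'|$ whenever $|x|,|x'|\le3Mr$ and $r\le|x-x'|\le2r$.
\end{enumerate}
On this event, set $x_0=0$.
As long as $|x_i|<|y|-r$, let $x_{i+1}$ be the first vertex of the geodesic after $x_i$ whose distance from $x_i$ is at least $r$.
Such a vertex exists because $|y-x_i|>r$.
By (i), we have $|x_{i+1}-x_i|\le2r$, and hence $|x_{i+1}|\le3Mr$.

The procedure stops at a vertex $x_n$ with $|x_n|\ge|y|-r$. By (ii),
\[
  T(0,y)\ge\sum_{i<n}T(x_i,x_{i+1})\ge(1-\delta)g_-(r)\Big(1-\frac1M\Big)|y| .
\]
Take expectations, let $r\to\infty$, and then let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Fix $\delta\in(0,1/2)$ and $M\ge\max\{2M_0,1/\delta\}$, with $M_0$ from Lemma \ref{lem:rotate}.
That lemma gives $g_+(Mr)\le(1+2\delta)g_-(r)$.
By Lemma \ref{lem:chop},
\[
  \limsup_{r\to\infty}\frac{g_+(Mr)}{g_-(Mr)}\le\frac{1+2\delta}{1-\delta}.
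\]
Hence $g_+(r)\sim g_-(r)$.
The region $\delta r\le|x|\le3r$ is covered by boundedly many overlapping annuli of the form $r'\le|x|\le2r'$.
It follows that, for every $\delta>0$,
\begin{equation}\label{eq:isotropy}
  g(x)/g(re_1)\to1\quad\text{as }r\to\infty\text{ in }\N,\text{ uniformly in }\delta r\le|x|\le3r .
\end{equation}

Define
\[
  r=\rho(t)\coloneqq\min\{n\in\N:\bbE[T(0,ne_1)]\ge t\}.
\]
Then $t\le\bbE[T(0,re_1)]\le t+1/J(e_1)$.
By \eqref{eq:order} we get $\tau(r)\asymp t$, that is, $\rho(t)\asymp t(\log t)^{(d+1)/2}$.
For $|x|<\delta r$ and large $t$, Proposition \ref{prop:upper} gives $\bbE[T(0,x)]\le C\delta t$, with $C$ independent of $\delta$.
Combining this with \eqref{eq:isotropy} and Lemma \ref{lem:lln}, we obtain
\[
  \max_{|x|\le3r}\Big|\frac{T(0,x)}t-\frac{|x|}r\Big|\to0\qquad\text{in probability.}
\]

So for every $\delta\in(0,1)$, with probability tending to one, $B_t$ contains all lattice points with $|x|\le(1-\delta)r$ and none with $(1+\delta)r\le|x|\le3r$.
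By Lemma \ref{lem:bigjump}, with probability tending to one, every point of $B_t$ is joined to $0$ by a path in $B_t$ whose edges have length at most $r$.
Such a path cannot jump over the latter annulus.
Hence $R_t^-\ge(1-\delta)r$ and $R_t^+\le(1+\delta)r$ with probability tending to one.
Since $R_t^-\le R_t^++1$, the theorem follows.
\end{proof}

\section{Proof of Proposition \ref{prop:lower}}\label{sec:lower}
A direct first moment bound over all paths would only reproduce the branching random walk, which has infinite speed for heavy-tailed $J$ \cite{Dur83}.
We therefore take first moments on one scale at a time, and lower the parameter of the Laplace transform between scales by Jensen's inequality.
This is a form of the fractional moment method known from multiplicative cascades \cite{KP76}.
The exponent $(d+1)/2$ enters through the next lemma, which describes the Laplace transform of $\e^{-|y|}$ near the boundary of its domain.

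\begin{Lemma}\label{lem:ellipse}
There is $C_0=C_0(d)$ such that for all $\ell\ge1$, $\eps\in(0,1]$ and unit vectors $u$,
\[
  \sum_{y\in\Z^d}\exp\Big(-\frac{|y|-(1-\eps)\,y\cdot u}\ell\Big)\le C_0\,\ell^d\,\eps^{-(d+1)/2}.
\]
\end{Lemma}
\begin{proof}
Let $\theta=1-\eps$ and $Q(y)=|y|-\theta\,y\cdot u$.
The function $Q$ is $2$-Lipschitz and positively homogeneous.
So the sum is at most
\[
  \e^{\sqrt d}\int_{\R^d}\e^{-Q(y)/\ell}\,\mathrm dy=\e^{\sqrt d}\,d!\,\ell^d\,\mathrm{vol}\{Q\le1\}.
\]
The set $\{Q\le1\}$ is an ellipsoid with one semi-axis $(1-\theta^2)^{-1}$ and $d-1$ semi-axes $(1-\theta^2)^{-1/2}$.
It remains to note that $1-\theta^2\ge\eps$.
\end{proof}

Cutting one path produces several paths, so the induction has to treat several at once.
Let $\sigma=((x_i,y_i))_{1\le i\le n}$ be a finite list of pairs of lattice points.
Let $T_k(\sigma)$ be the infimum of $\sum_i\omega(\pi_i)$ over all families of paths $\pi_i$ from $x_i$ to $y_i$ such that every edge has length at most $2^k$ and no edge occurs twice in the family.
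Paths without edges are allowed, and $\inf\emptyset=\infty$.
For a single pair this agrees with $T_k(x,y)$.
For $k=-1$ no edge is available, so $T_{-1}(\sigma)$ is zero if $x_i=y_i$ for all $i$, and infinite otherwise.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $D=16\e C_0$ and $v_{-1}=3^{1/p}Da^*$. For $k\ge0$ define
\[
  \eps_k=\Big(\frac{Da_k}{v_{k-1}}\Big)^p,\qquad v_k=\frac{v_{k-1}}{1-\eps_k},\qquad\beta_k=\frac{v_{k-1}}{2^k}.
\]
By induction, $v_k$ is non-decreasing and $\eps_k\le1/3$. Consequently
\begin{equation}\label{eq:beta}
  \frac{\beta_k}{\beta_{k-1}}=\frac1{2(1-\eps_{k-1})}\le\frac34\qquad\text{for }k\ge1 .
\end{equation}
Since $p\le1$, we also have
\[
  v_k^p\le v_{k-1}^p\big(1+\tfrac32\eps_k\big)=v_{k-1}^p+\tfrac32(Da_k)^p .
\]
Now $a_j\le(a^*\vee1)(a_j\wedge1)$ and $V_k\ge V_0=(2dJ(e_1))\wedge1$.
Hence $v_k\le C_2V_k$, and so $\beta_k\le C_2/\tau(2^k)$, where $C_2$ depends only on $d$, $J(e_1)$ and $a^*$.

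We claim that for all $k\ge0$ and all lists $\sigma$,
\begin{equation}\label{eq:induction}
  \bbE\big[\e^{-\beta_kT_k(\sigma)}\big]\le\prod_{i=1}^n16\exp\Big(-\frac{\beta_k|y_i-x_i|}{v_k}\Big).
\end{equation}
Because $\beta_k/v_k=(1-\eps_k)2^{-k}\ge2^{-k-1}$, the proposition follows from \eqref{eq:induction} for a single pair and Markov's inequality.

We prove \eqref{eq:induction} by induction.
Fix $k\ge0$ and, if $k\ge1$, assume the claim for $k-1$.
Write $\ell=2^k$, $\eps=\eps_k$ and $\beta=\beta_k$, and define functions on $\Z^d$ by
\[
  f(x)=8\e^{-|x|/\ell},\qquad h(x)=16\e^{-(1-\eps)|x|/\ell},\qquad\kappa(z)=\frac{J(z)}\beta\mathbf 1\{z\in\cS_k\}.
\]
The right-hand side of \eqref{eq:induction} equals $\prod_ih(y_i-x_i)$.

\medskip\noindent
\textbf{Step 1:} \emph{The smaller scales.}
For every list $\sigma'=((x_i',y_i'))_i$ we have
\begin{equation}\label{eq:jensen}
  \bbE\big[\e^{-\beta T_{k-1}(\sigma')}\big]\le\prod_if(y_i'-x_i').
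\end{equation}
For $k=0$ this follows from the description of $T_{-1}$.
For $k\ge1$, Jensen's inequality bounds the left-hand side by
\[
  \bbE\big[\e^{-\beta_{k-1}T_{k-1}(\sigma')}\big]^{\beta_k/\beta_{k-1}}.
\]
Now use the induction hypothesis and \eqref{eq:beta}, together with $16^{3/4}=8$ and $\beta_k/v_{k-1}=1/\ell$.

\medskip\noindent
\textbf{Step 2:} \emph{Cutting at the big jumps.}
A \emph{skeleton} $\xi$ for $\sigma$ assigns to each $i$ a finite, possibly empty, sequence of oriented edges
\[
  (u_{i,1},u_{i,1}'),\dots,(u_{i,m_i},u_{i,m_i}')
\]
of scale $k$, such that no unoriented edge occurs twice in $\xi$.
Let $\omega(\xi)$ be the total weight of these edges.
Let $\sigma_\xi$ be the list of the gaps
\[
  (x_i,u_{i,1}),\ (u_{i,1}',u_{i,2}),\ \dots,\ (u_{i,m_i}',y_i),\qquad1\le i\le n,
\]
where for $m_i=0$ the only gap is $(x_i,y_i)$.

Take a family of paths admissible for $T_k(\sigma)$.
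Its edges of scale $k$ form a skeleton $\xi$, and the remaining pieces are admissible for $T_{k-1}(\sigma_\xi)$. Therefore
\[
  \e^{-\beta T_k(\sigma)}\le\sum_\xi\e^{-\beta\omega(\xi)}\,\e^{-\beta T_{k-1}(\sigma_\xi)}.
\]
For fixed $\xi$, the weights of its edges are independent of each other and of $T_{k-1}(\sigma_\xi)$.
We take expectations, use \eqref{eq:laplace} and \eqref{eq:jensen}, and then drop the condition that the edges be distinct.
The sum factorizes over $i$, and we obtain
\begin{equation}\label{eq:series}
  \bbE\big[\e^{-\beta T_k(\sigma)}\big]\le\prod_{i=1}^nG(y_i-x_i),\qquad G\coloneqq\sum_{m\ge0}f*(\kappa*f)^{*m},
\end{equation}
where $*$ denotes convolution on $\Z^d$.

\medskip\noindent
\textbf{Step 3:} \emph{Summing the series.}
It remains to show that $G\le h$.
If $a_k=0$, then $G=f\le h$. So let $a_k>0$.

The function $\kappa$ is supported on $|z|\le\ell$ and has total mass $a_k\ell^{-d}/v_{k-1}$. Hence
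\[
  \kappa*h\le\frac{\e\,a_k}{\ell^dv_{k-1}}\,h .
\]
Given $x$, choose a unit vector $u$ with $x\cdot u=|x|$.
Then $|x-y|\ge|x|-y\cdot u$ for all $y$, and Lemma \ref{lem:ellipse} gives
\[
  (f*h)(x)\le8h(x)\sum_y\exp\Big(-\frac{|y|-(1-\eps)\,y\cdot u}\ell\Big)\le8C_0\,\ell^d\eps^{-1/p}\,h(x).
\]
By the choice of $\eps$ and $D$, these two bounds combine to
\[
  f*\kappa*h\le8\e C_0\,\frac{a_k}{v_{k-1}}\,\eps^{-1/p}\,h=\frac h2 .
\]
We also have $f\le h/2$.
By induction on $m$, the $m$-th term of $G$ is therefore at most $2^{-m-1}h$.
Thus $G\le h$, and \eqref{eq:series} gives \eqref{eq:induction}.
\end{proof}

\appendix
\section{From the time constant to the infected set}\label{app:shape}
We recall the classical argument \cite{Ric73,CD81} showing that, under \eqref{A1},
\begin{equation}\label{eq:shape}
  T(0,x)=\mu(x)+o(|x|)\qquad\text{almost surely as }|x|\to\infty .
\end{equation}
Let $\theta=J(e_1)/2$.
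A fixed shortest nearest-neighbour path gives $\bbE[\e^{\theta T(x,y)}]\le2^{\|x-y\|_1}$. Hence
\[
  \bbP\big(\theta T(x,y)>\|x-y\|_1+\sqrt{|x|}\big)\le(2/\e)^{\|x-y\|_1}\e^{-\sqrt{|x|}},
\]
which is summable over all pairs $(x,y)$.
By the Borel--Cantelli lemma, there is an almost surely finite $Y$ such that
\[
  \theta T(x,y)\le\|x-y\|_1+\sqrt{|x|}+Y\qquad\text{for all }x,y\in\Z^d .
\]
Given $\delta\in(0,1)$, there is a finite set $F\subset\Z^d\setminus\{0\}$ such that every $x$ of large norm is within distance $\delta|x|$ of a point $nz$ with $z\in F$ and $n\in\N$.
Then
\[
  |T(0,x)-\mu(x)|\le|T(0,nz)-n\mu(z)|+C\delta|x|+o(|x|).
\]
The first term on the right is $o(|x|)$ by Kingman's theorem, which proves \eqref{eq:shape}.

Suppose that $\mu$ is a norm.
By \eqref{eq:shape}, for every $\delta>0$ and all large $t$, the set $B_t$ contains $\Z^d\cap\{\mu\le(1-\delta)t\}$ and is contained in $\{\mu\le(1+\delta)t\}$.
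If instead $\mu\equiv0$, then \eqref{eq:shape} gives $\max_{|x|\le Kt}T(0,x)=o(t)$ for every $K$, so $R_t^-/t\to\infty$.

\section{Details on Remark \ref{rem:main} (a)}\label{app:example}
Let $d\ge2$ and $\psi:[1,\infty)\to[0,\infty)$.
For the kernels of Example \ref{exa} (c),
\[
  \sum_{z\ne0}\psi(|z|)J(z)=\sum_kw_ka_k,\qquad w_k\coloneqq2^{-k(d+1)}\psi(2^k).
\]
If $(w_k)$ is bounded, take $a_k=(k+1)^{-1/p}$.
Since $1/p>1$, the $\psi$-moment is finite, while $\sum_ka_k^p=\infty$.

If $(w_k)$ is unbounded, choose $1\le k_1<k_2<\cdots$ with $w_{k_i}\ge2^i$.
Take $a_0=1$, $a_{k_i}=2^{-i}$ and all other $a_k$ equal to zero.
Then the $\psi$-moment is infinite, while $\sum_ka_k^p<\infty$.

In either case, Theorem \ref{thm:criterion} shows that finiteness of the $\psi$-moment does not characterize finite speed.

\end{document}
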